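\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Ithm}{Theorem}
\newtheorem{Icor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{hyp}{Hypothesis}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\TT}{\mathbb T}
\newcommand{\II}{\mathbb I}
\newcommand{\bT}{\mathbf T}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
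\newcommand{\bchi}{\boldsymbol\chi}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Leo}{Leo}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\title[A $p$-converse theorem over totally real fields]{On the converse to the theorem of Gross--Zagier and Kolyvagin over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $p$-converse to the theorem of Gross--Zagier, Kolyvagin and Zhang for non-CM modular elliptic curves over any totally real field $F$, at every prime $p$ of potentially good ordinary reduction. The prime may be $2$ or may ramify in $F$, and there is no hypothesis on the residual representation. The main step shows that a non-exceptional zero of the anticyclotomic $p$-adic $L$-function of a Hilbert modular form produces a Selmer class. It uses theta series on $\mathrm U(2,2)$, together with a deformation of local conditions at auxiliary primes which makes Leopoldt's conjecture unnecessary.
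\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix a totally real field $F$ of degree $d$, a prime $p$, and an isomorphism $\mathbf C\simeq\overline\Q_p$. Let $\pi$ be the representation of $\PGL_2(\A_F)$ generated by a Hilbert newform of even weights $\geq2$, and let $w(\pi)$ be its root number. We normalize its $p$-adic Galois representation $V_\pi$ so that the determinant is the cyclotomic character $\epsilon$. Two hypotheses will appear.

\begin{hyp}[ORD]
The representation $\pi$ is nearly ordinary at every $v\mid p$.
\end{hyp}

\begin{hyp}[JL]
Either $d$ is odd, or $\pi_v$ is a discrete series representation at some finite place $v\nmid p$.
\end{hyp}

Under (ORD) there are exact sequences $0\to V_v^+\to V_\pi\to V_v^-\to0$ of $G_{F_v}$-modules for $v\mid p$. Here $V_v^+$ carries the positive Hodge--Tate weights, the weight of $\epsilon$ being $1$. In parallel weight two, (JL) ensures that $\pi$ occurs on a Shimura curve.

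The Euler system of Heegner points bounds Selmer groups when the $L$-function vanishes to order at most one. Our results go in the opposite direction.

\begin{Ithm}\label{thmE}
Let $E/F$ be a modular elliptic curve without complex multiplication. Suppose that at each place above $p$ the reduction of $E$ is potentially good ordinary or potentially multiplicative, and is not split multiplicative. Let $r$ be the corank of $\Sel_{p^\infty}(E/F)$. If $r=0$, or if $r=1$ and {\rm(JL)} holds, then
\[
\ord_{s=1}L(E/F,s)=\operatorname{rank}E(F)=r
\]
and the Tate--Shafarevich group $\Sha(E/F)$ is finite.
\end{Ithm}

Every elliptic curve admits such primes $p$, so we obtain a statement in which no prime appears.

\begin{Icor}\label{corE}
Let $E/F$ be a modular elliptic curve without complex multiplication.
\begin{enumerate}
\item $L(E/F,1)\neq0$ if and only if $E(F)$ and $\Sha(E/F)$ are finite.
\item Suppose that $d$ is odd, or that the representation attached to $E$ is a discrete series at some finite place. Then $L(E/F,s)$ has a simple zero at $s=1$ if and only if $E(F)$ has rank one and $\Sha(E/F)$ is finite.
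\end{enumerate}
\end{Icor}

Theorem \ref{thmE} comes from two results on Hilbert modular forms.

\begin{Ithm}\label{thm1}
Let $\pi$ have parallel weight two, no complex multiplication, and $w(\pi)=-1$. Assume {\rm(ORD)} and {\rm(JL)}, and that no $V_v^-$ is the trivial character. If $\dim H^1_f(F,V_\pi)=1$, then $L'(\pi,1/2)\neq0$.
\end{Ithm}

\begin{Ithm}\label{thm0}
Let $\pi$ have arbitrary even weights and satisfy {\rm(ORD)}. Let $K/F$ be a CM quadratic extension, split at the places above $p$, by which $\pi$ has no complex multiplication. Let $\chi$ be a finite order character of $K^\times\A_F^\times\backslash\A_K^\times$ with $w(\pi_K\otimes\chi)=+1$, and assume that $V_v^-\otimes\chi_w$ is non-trivial for all $w\mid v\mid p$. If $H^1_f(K,V_\pi\otimes\chi)=0$, then $L(\pi_K\otimes\chi,1/2)\neq0$.
\end{Ithm}

Theorem \ref{thm0} is a converse to \cite[Theorem 2]{Wang}. Theorems \ref{thm1} and \ref{thm0} both rest on Theorem \ref{main}, which allows $p$-adic eigenforms and $p$-adic characters. That theorem is a pointwise form of the divisibility in the anticyclotomic main conjecture opposite to the one proved in \cite{Wang}. We do not compare multiplicities of zeros, and we do not treat non-ordinary primes or exceptional zeros.

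\subsection{Strategy of the proof}
\begin{itemize}
\item Sections 2--4 introduce Selmer groups, $p$-adic toric periods on a definite quaternion algebra, and ordinary cusp forms on $\mathrm U(2,2)$.

\item In Section 5 we lift a quaternionic eigenform with Galois representation $V$ to a theta series $\Theta$ on $\mathrm U(2,2)$ with Galois representation $V\oplus\epsilon\oplus1$. The singular Fourier coefficients of $\Theta$ are toric periods. When these vanish, $\Theta$ is congruent to cusp forms modulo every power of $p$.

\item In Section 6, Ribet's method turns these congruences into a non-split extension of $1$ by $V$ or by $\epsilon$. The first is a Selmer class. The second is a counterexample to Leopoldt's conjecture, and has to be excluded by other means. We use primes $\fq$ whose norm is $p$-adically close to $1$, and replace the condition ``unramified at $\fq$'' by
\[
\text{inertia}-1=\mu\,P(\text{Frobenius}),
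\]
where $\mu$ is a variable and $P$ is a polynomial with a simple zero at $1$. Since $\Theta$ is non-tempered at $\fq$, it satisfies the corresponding automorphic condition for all $\mu$. The unwanted extensions do not satisfy the Galois condition.

\item Section 7 proves Theorem \ref{thm1}. If the Heegner point is torsion, level raising in a Hida family gives definite eigenforms whose anticyclotomic $p$-adic $L$-functions have zeros tending to the trivial character. The limit of the resulting Selmer classes contradicts the rank one hypothesis. Section 8 deduces the other results.
\end{itemize}

\subsection{Historical remark}
Over $\Q$, the first general converse theorems for non-CM curves are those of Skinner--Urban \cite{SU} in rank zero, and of Skinner \cite{Sk} and W.~Zhang \cite{ZhW} in rank one. Zhang's proof uses the level raising of Bertolini--Darmon \cite{BD}, as does ours. OpenAI \cite{OA} has announced the $p$-converse for every elliptic curve over $\Q$ and every $p$; see the exposition \cite{BT}. That argument passes through the $p$-adic logarithm of a Heegner point. It uses a theta lift to $\mathrm U(3,1)$ whose constant terms are governed by a toric period, and it needs only one coefficient of bounded valuation. Section 5 applies the same principle to a different group.

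Over totally real fields, the direct implications are due to S.~Zhang, Yuan--Zhang--Zhang, Nekov\'a\v r and others \cite{ZhS,YZZ,Ne1,Ne2}, and Wang \cite{Wang} treats small parallel weights. In the converse direction, Wan \cite{Wan} extended the Eisenstein congruences of \cite{SU} to $F$. Tamiozzo \cite{Ta} and Troletti \cite{Tr} develop the level raising method in weight two, and Li \cite{Li} obtains a leading term formula assuming a main conjecture. To our knowledge, these converse results all need $p$ odd and unramified in $F$, and an irreducible residual representation subject to further conditions.

We borrow several other ideas. The lattice argument is Ribet's \cite{Ri}. Limits along ultrafilters are used in a similar way in \cite{NT,Sw}, following Scholze and Pan. Our deformed local condition is related to the transverse condition of Mazur--Rubin, and the degeneration of the Hecke algebra at $\fq$ is familiar from the Taylor--Wiles method. Lemma \ref{AO} follows the method of Cornut \cite{Co} and Aflalo--Nekov\'a\v r \cite{AN}. Heegner classes in Hida families go back to Howard \cite{Ho}; see also \cite{Di}.

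Section 4 uses Mok's classification \cite{Mok}. The results on which it was conditional are supplied in \cite{AGIKMS,HD}.

\subsection{Notations and conventions}
Let $\Phi/\Q_p$ be a sufficiently large finite extension with integers $\cO$, and put $R=\overline\Z_p$. We write $F_p=F\otimes\Q_p$ and $\cO_p=\cO_F\otimes\Z_p$. The symbol $\Fr$ denotes a geometric Frobenius element, and class field theory matches it with a uniformizer.

The field $K$ is always a CM quadratic extension of $F$ which splits above $p$. Its conjugation is $c$ and its quadratic character is $\eta$. Above each place $v$ of $F$ we fix a place $w$ of $K$. The letter $S$ denotes a finite set of finite places of $F$, and also the places of $K$ above them. It contains the places above $p$, those ramified in $K/\Q$, and at least one place not above $p$. We put $G_\infty=\Gal(\overline K/K(\mu_{p^\infty}))$. In arguments indexed by an integer $n$, \emph{bounded} means bounded independently of $n$.

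\section{Selmer groups}

\subsection{Admissible representations}
Let $V$ be a two-dimensional representation of $G_{K,S}$ over $\Phi$ with $V^c\simeq V^\vee(1)$. Suppose given exact sequences $0\to V_w^+\to V\to V_w^-\to0$ at all $w\mid p$, with $V_{\bar w}^-\simeq(V_w^+)^\vee(1)$.

\begin{defn}
We call $V$ \emph{admissible} if:
\begin{enumerate}
\item $V$ is absolutely irreducible;
\item $H^0(K_w,V)=0$ for all $w\in S$ not above $p$;
\item for all $w\mid p$, the character $V_w^-$ is non-trivial and the ratio $V_w^+/V_w^-$ has infinite order.
\end{enumerate}
We then put
\[
\Sel(K,V)=\ker\Big\{H^1(G_{K,S},V)\to\prod_{w\mid p}H^1(K_w,V_w^-)\Big\}.
\]
\end{defn}

By duality, $V_w^+\neq\epsilon$ for $w\mid p$. At the other places of $S$ we have $\Hom_{G_{K_w}}(V,\epsilon)=0$ and $H^1(K_w,V)=0$.

\begin{lm}\label{BK}
Let $V=V_\pi\otimes\chi$, where $\pi$ satisfies {\rm(ORD)} and has no complex multiplication by $K$, and $\chi$ is anticyclotomic of finite order. If no $V_w^-$ is trivial, then $V$ is admissible and $\Sel(K,V)=H^1_f(K,V)$.
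\end{lm}

\begin{proof}
Irreducibility is standard. Condition (2) holds because $V$ is pure of weight $-1$ at every finite place, and (3) holds because the Hodge--Tate weights are distinct. Let $w\mid p$. Every class in $H^1(K_w,V_w^+)$ is de Rham, and $H^1_g(K_w,V)=H^1_f(K_w,V)$ by purity. This gives one inclusion. The other follows from $H^1_f(K_w,V_w^-)=0$.
\end{proof}

\subsection{Special elements in the Galois group}
Put
\[
\Leo=\ker\Big\{H^1(G_{K,S},\Phi(1))\to\prod_{w\in S}H^1(K_w,\Phi(1))\Big\},\qquad\delta=\dim\Leo .
\]
By Kummer theory $\delta$ is the Leopoldt defect of $F$, so $\delta<d$. Let $\widetilde K$ be the compositum of the $\Z_p$-extensions of $K$.

\begin{lm}\label{elements}
If $V$ is admissible, there are twelfth powers $g_1,\dots,g_\delta$ of elements of $G_\infty$ such that:
\begin{enumerate}
\item $g_1,g_1^c,\dots,g_\delta,g_\delta^c$ are linearly independent in $\Gal(\widetilde K/K)$;
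\item no non-zero class in $\Leo$ vanishes at all the $g_i$;
\item no $g_i$ has the eigenvalue $1$ on $V$.
\end{enumerate}
\end{lm}

\begin{proof}
Each condition is implied by the non-vanishing of an analytic function on a power of a compact $p$-adic Lie quotient of $G_\infty$. Elements near the identity are twelfth powers. It therefore suffices to satisfy each condition separately, arbitrarily near the identity.

The $\pm1$-eigenspaces of $c$ on $\Gal(\widetilde K/K)\otimes\Q$ have dimensions $1+\delta$ and $d$. On the span of $G_\infty$ they have dimensions $\delta$ and $d$, which gives (1). Condition (2) can be met because restriction to an open subgroup of $G_\infty$ is injective on $H^1(K,\Phi(1))$.

Suppose (3) fails near the identity. Then $\tr=1+\det$ on an open subgroup of $G_\infty$ which is normal in $G_K$. By irreducibility this subgroup acts trivially. The Lie algebra of the image of $G_K$ is then centralized by $G_K$, hence is scalar. This is impossible because $V_w^+/V_w^-$ has infinite order.
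\end{proof}

\section{Automorphic forms on quaternion algebras}

\subsection{Ordinary eigenforms}
Let $B\supset K$ be a totally definite quaternion algebra over $F$, unramified outside $S$. It is split above $p$. Let $C$ be the torus $K^\times/F^\times$ over $F$.

\begin{defn}
An \emph{ordinary eigenform} is a non-zero continuous function $f:B^\times\backslash\widehat B^\times/\widehat F^\times\to\cO$ with the following properties.
\begin{enumerate}
\item It is fixed by $\sm1{\cO_p}01$ and by an open compact subgroup away from $p$. At $v\notin S$, this subgroup is the unit group of a maximal order containing $\cO_{K,v}$.
\item There is a character $\kappa:F_p^\times\to\cO^\times$ such that, for all $a\in\cO_p\cap F_p^\times$,
\[
(U_af)(x):=\sum_{b\in\cO_p/a}f\big(x\sm ab01\big)=\kappa(a)f(x).
\]
\item It is an eigenvector of $T_v$ for $v\notin S$. The eigenvalues are the traces of arithmetic Frobenius on a two-dimensional representation $V_f$ of $G_{F,S}$ with determinant $\epsilon$. Above $p$, this representation has the subcharacter $\epsilon\kappa$ and the quotient $\kappa^{-1}$.
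\end{enumerate}
\end{defn}

\subsection{Toric periods}
Call $\varsigma\in\GL_2(F_p)$ \emph{generic} if, at each $v\mid p$, its second column is not an eigenvector of $K_v$. Put $x_a=\varsigma\diag(a,1)$, and let $C_a\subset C(F_p)$ be the stabilizer of $x_a\PGL_2(\cO_p)$. For a continuous character $\chi$ of $C(F)\backslash C(\A_f)$, define
\[
P_\chi(f)=\operatorname{vol}(C^p)\lim_{a\to0}\ \kappa(a)^{-1}\sum_{t\in C(F)\backslash C(\A_f)/C^pC_a}\chi(t)^{-1}f(tx_a).
\]
Here $C^p\subset C(\A_f^p)$ is any compact open subgroup fixing $f$ and $\chi$, and the maximal compact subgroup $C^p_{\max}$ has volume one. As a function of $\chi$, this is the theta element of $f$.

\begin{lm}\label{limit}
The limit exists. Up to a non-zero scalar it is independent of the generic element $\varsigma$.
\end{lm}

\begin{proof}
For small $a$ and $t\in C_a$, we have $x_a^{-1}tx_a=\sm1b01u$ with $u$ lower triangular and close to $1$. For $a'\in\cO_p\cap F_p^\times$, the map $t\mapsto b$ is a bijection $C_a/C_{aa'}\to\cO_p/a'$. Thus $tx_{aa'}$ is uniformly close to $x_a\sm{a'}b01$, and property (2) shows that the sums form a Cauchy net.

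The generic elements form one orbit under $C(F_p)$ on the left and the lower triangular group on the right. Elements of $C(F_p)$ and diagonal matrices change the limit by values of $\chi$ and $\kappa$. Lower unipotent matrices do not change it.
\end{proof}

The same formula defines $P_\chi$ on the span of the prime-to-$p$ translates of $f$. It is a linear form on which $C(\A_f^p)$ acts by $\chi$.

\begin{lm}\label{test}
Let $\chi$ be trivial on $C^p_{\max}$. Suppose that one of the following holds at each $v\nmid p$.
\begin{enumerate}
\item[(a)] $v$ splits in $K$, and $f$ is a $T_v$-eigenvector fixed by the units of a maximal order containing $\cO_{K,v}$.
\item[(b)] $v$ does not split, and $f$ is an eigenvector for the Hecke algebra of a compact open subgroup $U_v\subset B_v^\times/F_v^\times$ which contains $C(F_v)$ and fixes $f$.
\item[(c)] $v$ splits, and $f$ is the new vector of an irreducible generic representation of $B_v^\times$, in a basis diagonalizing $K_v$.
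\end{enumerate}
If $P_\chi(f)=0$, then $P_\chi$ vanishes on all prime-to-$p$ translates of $f$.
\end{lm}

\begin{proof}
We argue one place at a time. It suffices to show that a $\chi_v$-equivariant linear form on the $B_v^\times$-span of $f$ is zero if it kills $f$.

In case (a), the form defines a $T_v$-eigenfunction on the tree which vanishes on the apartment of $K_v$. The stabilizer of a vertex in $C(F_v)$ permutes its outward neighbours transitively. So the function vanishes, by induction on the distance to the apartment.

In case (b), every double coset $C(F_v)bC(F_v)$ is stable under inversion. Hence the Hecke algebra of any open subgroup $U'$ with $C(F_v)\subset U'\subset U_v$ is commutative. It commutes with the idempotent of $U_v$, so it preserves the line through $f$. Thus $f$ spans the $C(F_v)$-invariants.

Case (c) follows from uniqueness of the toric functional and the fact that the zeta integral of the new vector is the $L$-factor.
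\end{proof}

The following theorem is proved in Sections 4--6.

\begin{thm}\label{main}
Let $f$ be an ordinary eigenform and $\chi:C(F)\backslash C(\A_f)\to\cO^\times$ a continuous character unramified outside $S$. Assume that $V=V_f|_{G_K}\otimes\chi$ is admissible, and that $K_v^\times$ acts on $f$ by $\chi$ for each non-split $v\in S$. If $P_\chi$ vanishes on all prime-to-$p$ translates of $f$, then $\Sel(K,V)\neq0$.
\end{thm}

\section{Hermitian modular forms}

\subsection{Levels and Hecke operators}
Let $G$ be the quasi-split unitary group in four variables for $K/F$. Its Siegel parabolic consists of the products $n(b)m(A)$, with $b$ hermitian and $A\in\GL_2(K)$. At a split place we identify $G(F_v)$ with $\GL_4(F_v)$ through $w$, so that this parabolic is block upper triangular.

A holomorphic form $\Psi$ has \emph{weight $k$} if its type at each real place is $\det^k\boxtimes\det^{-k}$. At $g\in G(\A_f)$ it has Fourier coefficients $a_\Psi(\beta,g)$, indexed by hermitian matrices $\beta\geq0$. They satisfy
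\begin{equation}\label{levi}
a_\Psi(\beta,m(A)g)=N_{K/\Q}(\det A)^{-k}a_\Psi(A^*\beta A,g)\qquad(A\in\GL_2(K)).
\end{equation}
We call $\Psi$ \emph{integral} if $a_\Psi(\beta,g)\in R$ for all $\beta$ and all $g\in G(\A_f^p)$. Congruences between forms refer to these coefficients.

Our levels $\cU$ are hyperspecial outside $S$. At $p$ they consist of the matrices in $\GL_4(\cO_p)$ which are upper unipotent modulo some $p^r$. For the other $v\in S$, let $N_v$ be the unipotent radical of the stabilizer of the first basis line. This parabolic has type $(1,3)$ if $v$ splits and is the Klingen parabolic otherwise. We take $\cU_v$ to be the product of $N_v(\cO_v)$ with a deep principal congruence subgroup. Then $\cU^p$ is neat.

Let $S_k(\cU)$ be the $R$-module of integral cusp forms. We use the following commuting operators:
\begin{itemize}
\item the standard operators $T_{w,j}$, $1\leq j\leq4$, at split places outside $S$;
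\item $U_{w,a}=[\cU\,m(\diag(a,1))\,\cU]$, for $v\in S$ not above $p$ and $0\neq a\in\cO_w$;
\item $U_t=N_{F_p/\Q_p}(t_1t_2/t_3t_4)^{k-2}[\cU t\cU]$, for dominant $t=\diag(t_1,\dots,t_4)\in\GL_4(F_p)$.
\end{itemize}
By \eqref{levi} and weak approximation, each coefficient of $U_t\Psi$ is a sum of coefficients of $\Psi$ multiplied by units. Modulo $p^n$ these units depend only on $k$ modulo $(p-1)p^n$. So all our operators preserve integrality and respect congruences between forms of congruent weights.

Let $S_k^{\rm ord}(\cU)$ be the summand on which all $U_t$ are invertible. There we write $U_t=\prod_j\chi_j(t_j)$, and for $w\mid p$ we put
\[
\psi_{w,j}=\epsilon^{3-j}\chi_j|_{K_w^\times},\qquad\psi_{\bar w,j}=\epsilon\,\psi_{w,5-j}^{-1}.
\]
At the other places of $S$ we put $\xi_w(a)=|a|_w^2U_{w,a}$.

For a finite set $Q$ of split primes outside $S$, let $\cU_0(Q)$ have Iwahori level at $Q$. Let $\Delta$ be the maximal $p$-quotient of $\prod_{\fq\in Q}(\mathbb F_\fq^\times)^4$, and let $\cU_1(Q)$ be the kernel of $\cU_0(Q)\to\Delta$. For $\fq\in Q$ of norm $q$, let $U_j$ be the double coset of the diagonal matrix with $j$ entries $\varpi_\fq$ followed by ones. Put $x_j=q^{j-3}U_jU_{j-1}^{-1}$. Fix a generator of $\mathbb F_\fq^\times$, let $u_j\in\Delta$ be its image in the $j$-th factor, and let $\nu_\fq$ be a corresponding element of inertia.

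\subsection{Lifting cusp forms}

\begin{prop}\label{lift}
\begin{enumerate}
\item Let $\Theta$ be integral of weight $1$ and level $\cU$. Suppose that $a_\Theta(\beta,g)\equiv0\pmod{p^n}$ for all singular $\beta$ and all $g\in G(\A_f^p)$. For sufficiently divisible $m$, the form $\Theta$ is congruent modulo $p^n$ to an element of $S_{1+m}(\cU)$.
\item The rank of $S_k^{\rm ord}(\cU)$ is bounded independently of $k\geq3$. Given $N$, for sufficiently divisible $m$ there is an injection $S_k(\cU)/p^N\to S_{k+m}(\cU)/p^N$ preserving Fourier coefficients.
\item Given $k$ and $Q$, the module $S_{k+m}^{\rm ord}(\cU_1(Q))$ is free over $R[\Delta]$ for sufficiently divisible $m$.
\end{enumerate}
\end{prop}

\begin{proof}
The Shimura variety of $G$ is a union of components of a PEL Shimura variety. Let $\cX$ be Lan's partial toroidal compactification of its ordinary locus, with boundary $D$ and Hodge line bundle $\omega$. We retain only the components of the special fibre which meet the cusps indexed by $G(\A_f^p)$. We use the following results of \cite[Chapters 5, 6 and Theorem 8.2.1.2]{Lan}, which allow any ramification at $p$.
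\begin{itemize}
\item $\cX$ is smooth, and $D$ is a relative normal crossings divisor with the usual boundary charts.
\item $\cX$ is proper over an open subscheme of a normal projective model of the minimal compactification. The special fibre of this subscheme is affine. It is a union of components of the non-vanishing locus of the Hasse invariant.
\item The higher direct images of $\cO_\cX(-D)$ under this proper map vanish.
\end{itemize}
Consequently $H^i(\cX\otimes R/p^n,\omega^k(-D))=0$ for $i>0$. By ampleness of $\omega$, a power of the Hasse invariant lifts to a form congruent to $1$ modulo $p$. After multiplication by a high power of this form, every section of $\omega^k(-D)$ over $\cX\otimes R/p^n$ extends to the projective model and lifts to a cusp form. Compare \cite[\S6]{HLTT}.

Every component of the special fibre of $D$ meets the fibre over a zero-dimensional cusp. Indeed, the intermediate boundary strata are finite \'etale over components of ordinary Hilbert modular varieties, and these have cusps. The $q$-expansion principle therefore shows that $\Theta\bmod p^n$ is a section of $\omega(-D)$. This proves (1).

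The injection in (2) is multiplication by a power of the lifted Hasse invariant. For $k\geq3$, cusp forms embed in Betti cohomology with coefficients of highest weight $(k-2,k-2,2-k,2-k)$, and $U_t$ has Hida's normalization for these coefficients. Modulo the maximal ideal, a strictly dominant normalized $t$ kills all weight spaces but one. So the ordinary cohomology has the same dimension as with constant coefficients, which bounds the rank.

For (3), the map $\cX_1(Q)\to\cX_0(Q)$ is an \'etale $\Delta$-torsor. This holds at the boundary because the levels are neat and have the same intersection with every unipotent subgroup. By the vanishing above and Hochschild--Serre, the sections of $\omega^k(-D)$ on the special fibre of $\cX_1(Q)$ form a $\Delta$-module with no higher cohomology. Its ordinary summand is finite-dimensional by (2), hence free over the group algebra of the $p$-group $\Delta$. For sufficiently divisible $m$, this summand is the reduction of $S_{k+m}^{\rm ord}(\cU_1(Q))$.
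\end{proof}

\subsection{Galois representations}

\begin{prop}\label{galois}
Let $y$ be a system of eigenvalues in $S_k^{\rm ord}(\cU_1(Q))$ with $k\geq3$. There is a semisimple representation $\rho_y:G_{K,S\cup Q}\to\GL_4(\overline\Q_p)$ with $\rho_y^c\simeq\rho_y^\vee(1)$ and the following properties.
\begin{enumerate}
\item At a split place $w\notin S\cup Q$ of norm $q$, the characteristic polynomial of $\Fr_w$ is $\sum_j(-1)^jq^{j(j-5)/2}T_{w,j}X^{4-j}$.
\item At every $w\mid p$ there is a stable flag with successive characters $\psi_{w,1},\dots,\psi_{w,4}$, starting from the subobject. On an open subgroup of inertia these are $\epsilon^k,\epsilon^{k-1},\epsilon^{2-k},\epsilon^{1-k}$.
\item At $\fq\in Q$, the semisimplification is a sum of characters with $\Fr_\fq\mapsto x_j$ and $\nu_\fq\mapsto u_j$.
\item Either $\rho_y$ is pure of weight $-1$, in which case we call $y$ \emph{tempered}, or at each $w\mid p$ we have $\psi_{w,1}=\epsilon\psi_{w,2}$ or $\psi_{w,3}=\epsilon\psi_{w,4}$.
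\item If $y$ is tempered and $v\in S$ is not above $p$, then $\rho_y|_{G_{K_w}}$ has the subcharacter $\xi_w$.
\end{enumerate}
\end{prop}

\begin{proof}
The system $y$ occurs in a cuspidal representation $\Pi$ which is a discrete series at infinity. By \cite{Mok}, $\Pi$ has a parameter $\boxplus_i\Pi_i\boxtimes[m_i]$ with $\Pi_i$ cuspidal and conjugate self-dual. Up to twist each $\Pi_i$ is regular algebraic. By \cite{Ca} it is tempered, and its Galois representation satisfies local-global compatibility at all finite places. Form the corresponding sum, normalized by $|\det|^{-3/2}$, and twist it by $\epsilon^2$. This gives (1) and (3), and (2) follows as in \cite[Theorem 2.4]{Th}.

If some $m_i>1$, two of the $\psi_{w,j}$ have ratio $\epsilon$. The inertial exponents leave only the possibilities in (4).

If all $m_i=1$, then $\Pi_v$ lies in the tempered packet whose base change is $(\boxplus\Pi_i)_w$. The $U_{w,a}$-eigenvector gives a character of $K_w^\times$ in the Jacquet module of $\Pi_v$ along $N_v$. (Only eigenvectors with non-zero eigenvalues will occur below, and (5) is meant for these.) Transfer commutes with Jacquet functors \cite{Moe}, so this character occurs as a first exponent of the base change. Such an exponent is the initial member of a segment. It corresponds to a line in the kernel of monodromy, which gives (5).
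\end{proof}

\begin{lm}\label{regular}
Let $y$ be tempered and $\gamma\in G_\infty$. In some neighbourhood of $\gamma^{12}$ in $G_\infty$, the elements $g$ for which $\rho_y(g)$ has distinct eigenvalues form a dense open set.
\end{lm}

\begin{proof}
Let $\mathcal H\supset\mathcal H_1$ be the Zariski closures of the images of $G_K$ and $G_\infty$. Both are reductive, and $\mathcal H/\mathcal H_1$ is abelian. By Proposition \ref{galois}(2), a maximal torus of $\mathcal H^\circ$ has four distinct weights.

Suppose two of them agree on a maximal torus of $\mathcal H_1^\circ$. A power of their ratio then defines a Hodge--Tate character of an open subgroup of $G_K$ which factors through the cyclotomic extension. It is pure of weight zero, hence of finite order. This forces the two weights to be equal, a contradiction.

So a maximal torus of $\mathcal H_1^\circ$ has distinct weights. The component of $\rho_y(\gamma)$ meets the normalizer of this torus, and the symmetric group on four letters has exponent $12$. Hence the component of $\rho_y(\gamma^{12})$ contains a diagonal translate of the torus, and so contains elements with distinct eigenvalues. Finally, any non-empty open subset of $G_\infty$ mapping to this component has Zariski dense image in it.
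\end{proof}

\section{Theta series}

\begin{prop}\label{theta}
Under the hypotheses of Theorem \ref{main}, there are a tame level $\cU^p$ and a constant $c_0$ with the following property. For each $n>c_0$ there is an integral form $\Theta$ of weight $1$ and tame level $\cU^p$ such that:
\begin{enumerate}
\item its singular coefficients vanish modulo $p^n$, and some coefficient divides $p^{c_0}$;
\item it is an eigenform modulo $p^n$, its Hecke polynomials are those of $V\oplus\epsilon\oplus1$, and
\[
\xi_w=1,\qquad(\psi_{w,1},\dots,\psi_{w,4})=(V_w^+,1,\epsilon,V_w^-);
\]
\item at every split $\fq\notin S$ we have $P_\fq(x_1)\Theta\equiv0\pmod{p^n}$, where
\[
P_\fq(X)=(X-1)\det(X-\Fr_\fq\mid V).
\]
\end{enumerate}
\end{prop}

\subsection{The dual pair}
Regard $B$ as a right hermitian $K$-space whose quadratic form is the reduced norm. Its unitary group is
\[
H=\{(b,z)\in B^\times\times K^\times:N(b)=N(z)\}/F^\times,
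\]
acting by $v\mapsto bvz^{-1}$. The stabilizer of $v\neq0$ is $\{(vtv^{-1},t)\}\simeq C$. Put $f_\chi(b,z)=f(b)\chi(z)^{-1}$.

This function on $H(\A_f)$ is non-zero. Otherwise $f$ would be supported where $\eta\circ N=-1$. Then $T_vf=0$ for all inert $v\notin S$, and $V$ would be reducible.

At a split place identify $H(F_v)$ with $\GL_2(F_v)$ through $w$. There $f_\chi$ transforms like $f\otimes\chi_w$. Above $p$ put $\kappa_1=\kappa\chi_w$ and $\kappa_2=\kappa^{-1}\chi_w$, so that $V_w^+=\epsilon\kappa_1$ and $V_w^-=\kappa_2$.

We use the Weil representation of $G\times H$ with trivial splitting characters. If $\beta(x)$ is the Gram matrix of $x=(v_1,v_2)\in B^2$, then
\[
\omega(n(b)m(A),h)\varphi(x)=\psi(\tr b\beta(x))\,|\det A|_K\,\varphi(h^{-1}xA).
\]
At a split place write $x=(X,Y)\in M_2(F_v)^2$. The $j$-th column of $X$ and the $j$-th row of $Y$ are the two components of $v_j$, and $h^{-1}x=(h^{-1}X,Yh)$. We scale the coordinates so that $\beta(x)=YX$ and $\psi_v$ has conductor $\cO_v$. Fourier transformation in $Y$ gives the model
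\begin{equation}\label{linear}
\omega(g,h)\varphi(Z)=|\det g|\,|\det h|^{-2}\varphi(h^{-1}Zg),\qquad Z\in M_{2\times4}(F_v).
\end{equation}
The last two columns of $Z$ are dual to the second and first rows of $Y$, in that order.

\subsection{Schwartz functions}
At infinity take the Gaussian. Outside $S$ take the characteristic function of pairs of vectors in the maximal order. At $v\in S$ we make the following choices.

\subsubsection*{$v\nmid p$ is split}
Take the characteristic function of $X\in M_2(\cO_v)$, $Y\in U_v$, where $U_v\subset\GL_2(\cO_v)$ is an open subgroup fixing $f_\chi$.

\subsubsection*{$v$ is not split}
Consider the condition
\begin{equation}\label{dual}
\psi(\tr b\beta(x))=1\quad\text{for all }n(b)\in N_v(\cO_v).
\end{equation}
It bounds $(v_1,v_1)$ and $(v_1,v_2)$. Fix a lattice $\Lambda_v\subset B_v$, and take the characteristic function of the pairs satisfying \eqref{dual} and $v_2\in\varpi_v^{-m}+\Lambda_v$. Since $v_2^\perp$ is anisotropic, $v_1$ stays in a fixed bounded set for large $m$. We choose $\Lambda_v$ to contain this set. We also take $m$ so large that $h^{-1}(1)\in1+\varpi_v^m\Lambda_v$ implies that $h$ fixes $f_\chi$. This is possible because the stabilizer of $1$ fixes $f_\chi$ by hypothesis.

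\subsubsection*{$v\mid p$}
Choose $r\geq1$ such that $f_\chi\bmod p^n$ is fixed by the principal congruence subgroup of level $p^r$. Take the characteristic function of
\[
X,Y\in M_2(\cO_p),\qquad X_{11}\equiv Y_{12}\equiv1\pmod{p^r}.
\]

\smallskip
For $r'\geq r$ put
\[
U_{r,r'}=\begin{pmatrix}1+p^r\cO_p&p^{r'}\cO_p\\ \cO_p&1+p^r\cO_p\end{pmatrix},\qquad f_{r'}(h)=\kappa_1(p)^{-r'}f_\chi(h\diag(p^{r'},1)).
\]
Then $U_{r,r}$ fixes $\varphi_p$, and $U_{r,r'}$ fixes $f_{r'}\bmod p^n$. The $U_p$-eigenproperty gives
\begin{equation}\label{dist}
f_r(h)\equiv\sum_{u\in U_{r,r}/U_{r,r'}}f_{r'}(hu)\pmod{p^n}.
\end{equation}
Let $U=U^pU_{r,r}$, where $U^p$ is neat, is hyperspecial outside $S$, and fixes $\varphi$ and $f_\chi$. Choose representatives for the double cosets and define
\[
\Theta(g)=\sum_{h\in H(F)\backslash H(\A_f)/U}f_r(h)\sum_{x\in B^2}\omega(g,h)\varphi(x).
\]
This is a holomorphic form of weight $1$, and the data away from $p$ do not depend on $n$. For $g\in G(\A_f^p)$ the finite part of $\omega(g)\varphi$ takes values in $R$. Hence $\Theta$ is integral, and
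\begin{equation}\label{coef}
a_\Theta(\beta,g)\equiv\sum_x\ \sum_{h\in H_x(F)\backslash H(\A_f)/U}f_r(h)\,\omega(g)\varphi(h^{-1}x)\pmod{p^n}.
\end{equation}
Here $x$ runs over the $H(F)$-orbits with Gram matrix $\beta$, and $H_x$ is the stabilizer.

\subsection{Fourier coefficients}
Let $\beta$ be singular. The choice of $\varphi_p$ forces $v_1\neq0$. Since $B$ is definite, $x$ spans the line through $v_1$, so $H_x\simeq C$. We show that each $H_x(\A_f)$-orbit contributes zero to \eqref{coef}.

Take $h=(b,z)$ in the support, and let $\mathbf x,\mathbf y$ be the components of $h^{-1}v_1$ at $p$. The group $h^{-1}H_x(F_p)h$ consists of the matrices
\[
1+\frac{\tau-1}{\mathbf y\mathbf x}\,\big((\mathbf y\mathbf x)1-\mathbf x\mathbf y\big),\qquad\tau\in F_p^\times.
\]
The matrix in parentheses is integral, and its upper right entry is a unit. Therefore $C_{(r')}=H_x(F_p)\cap hU_{r,r'}h^{-1}$ is defined by $\tau\equiv1\pmod{p^{r'}\mathbf y\mathbf x}$. It follows that $C_{(r)}/C_{(r')}\to U_{r,r}/U_{r,r'}$ is bijective, and that $(v_1^{-1}b)_p$ is generic. By \eqref{dist}, the sum of $f_r$ over the orbit of $h$ is congruent modulo $p^n$ to
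\[
\chi(z)^{-1}\kappa(p)^{-r'}\sum_{t\in C(F)\backslash C(\A_f)/C^pC_{(r')}}\chi(t)^{-1}f\big(t\,v_1^{-1}b\diag(p^{r'},1)\big)
\]
for all $r'\geq r$, with a fixed $C^p$. As $r'\to\infty$ this tends to a multiple of the period of a prime-to-$p$ translate of $f$. That period is zero by hypothesis and Lemma \ref{limit}.

Next fix $h_0$ with $f_\chi(h_0)\neq0$. Define a $\widehat K$-basis $e$ of $\widehat B$ as follows.
\begin{itemize}
\item Outside $S$ it is a basis of the maximal order.
\item At split $v\in S$ not above $p$ it is $X=Y=1$.
\item At non-split $v\in S$ it is a basis $(v_1,\varpi_v^{-m})$ satisfying \eqref{dual}.
\item At $p$ it is $X=1$, $Y=\sm0110$.
\end{itemize}
Choose a global basis $x$ sufficiently close to $h_0e$ at $p$, and choose $A$ away from $p$ with $xA=h_0e$ there. Up to the unit $|\det A|_K$, the coefficient $a_\Theta(\beta(x),m(A))$ is congruent to $\sum_hf_r(h_0h)\varphi(h^{-1}e)$.

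Away from $p$, the support of this sum consists of a fixed positive number of cosets, all fixing $f_\chi$. At $p$ it is the union of the cosets $\sm1b01U_{r,r}$ with $b\in\cO_p/p^r$, and
\[
\sum_bf_r\big(h_0\sm1b01\big)=f_\chi(h_0).
\]
So the coefficient has bounded valuation. This proves Proposition \ref{theta}(1).

\subsection{Hecke eigenvalues}
At split places outside $S$, the unramified theta correspondence adjoins $q^{\pm1/2}$ to the Satake parameters of $f_\chi$ \cite{Howe,Mi}. This gives the Hecke polynomials in (2).

Let $v\in S$ not lie above $p$. The function $\varphi_v$ is fixed by $N_v(\cO_v)$. Averaging $\varphi_v(v_1a,v_2)$ over the elements $n(b)\in N_v(\cO_v)$ imposes \eqref{dual}, and gives back $\varphi_v$. The double coset $U_{w,a}$ has degree $|a|_w^{-3}$, and the Weil representation contributes the factor $|a|_w$. Hence $U_{w,a}\varphi_v=|a|_w^{-2}\varphi_v$, that is, $\xi_w=1$.

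At $p$, let $z,z'$ be the rows of $Z$. In the model \eqref{linear}, $\varphi_p$ is a multiple of
\[
\varphi(z,z')=\one\big[z\in(1+p^r\cO_p)\times\cO_p^3\big]\ \one\big[z'\in\cO_p^3\times p^{-r}\cO_p\big]\ \psi(z_4').
\]
This is fixed by $\cU_p$. A diagonal unit $t$ acts on $\Theta$ by $\kappa_1(t_1)\kappa_2(t_4)$, and the centre acts by $\kappa_1\kappa_2$.

Let $\varpi$ be a uniformizer at a place above $p$ of norm $q$. For $j=1,2,3$, sum over the coset representatives $\sm{\varpi1_j}M0{1_{4-j}}$. The condition on the first row confines each column of $M$ to an affine hyperplane modulo $\varpi$. The character sum over the last column vanishes unless the first $j$ entries of $z'$ are congruent to $b$ times those of $z$, for some $b$ modulo $\varpi$. The result is
\[
q^{(j-1)(4-j)-j}\sum_{b\bmod\varpi}\varphi(\varpi z,z'-bz).
\]
The last sum is $q^2[U\diag(\varpi^{-1},1)U]\varphi$. The adjoint double coset acts on $f_r$ by $\kappa_1(\varpi)$. So the three unnormalized eigenvalues on $\Theta$ are
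\[
q\kappa_1(\varpi),\qquad q^2\kappa_1(\varpi),\qquad q\kappa_1(\varpi).
\]
With $k=1$ this gives $(\chi_1,\dots,\chi_4)=(\epsilon^{-1}\kappa_1,\epsilon^{-1},\epsilon,\epsilon\kappa_2)$, which proves (2).

For (3), let $\varphi_\fq$ be the characteristic function of $L^4$ in the model \eqref{linear}, where $L=\cO_\fq^2$. Let $\varphi_a$ be the characteristic function of the $Z$ whose first column $z_1$ has exact order $\varpi^a$ modulo $L$, and whose other columns lie in $L+\cO_\fq z_1$. Counting cosets gives
\[
x_1^m\varphi_\fq=\sum_{a=0}^mq^{-3a}\varphi_a,\qquad\text{so}\qquad(x_1-1)x_1^{a-1}\varphi_\fq=q^{-3a}\varphi_a .
\]
For $a\geq1$, the function $\varphi_a$ is a sum over the non-backtracking paths of length $a$ from $L$ in the tree, and each term depends only on the last two lattices. Therefore $\varphi_3-T\varphi_2+qT'\varphi_1=0$. Here $T$ replaces $L$ by the sum of its overlattices of index $q$, and $T'$ replaces it by $\varpi^{-1}L$. By \eqref{linear}, these operators act on the theta lift as $q^2T_\fq$ and $q^4S_\fq$ act on $f_\chi$. So $(x_1-1)(x_1^2-q^{-1}T_\fq x_1+q^{-1}S_\fq)$ kills $\Theta$ modulo $p^n$. This is (3). \qed

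\section{The congruence argument}

In this section we prove Theorem \ref{main}. Let $g_1,\dots,g_\delta$ be as in Lemma \ref{elements}. Fix $w\mid p$, and choose $\sigma,\sigma'\in G_{K_w}$ with $V_w^+(\sigma)\neq\epsilon(\sigma)$ and $V_w^-(\sigma')\neq1$. The Hecke operator
\[
\tau=(\psi_{w,1}-\epsilon\psi_{w,2})(\sigma)\cdot(\psi_{w,3}-\epsilon\psi_{w,4})(\sigma')
\]
vanishes at every non-tempered system of eigenvalues. Its eigenvalue on $\Theta$ is a fixed non-zero element of $\cO$.

When $\#Q\leq\delta$, the space $S_k^{\rm ord}(\cU_1(Q))[1/p]$ is a direct sum of Hecke-stable subspaces of bounded dimension. This follows from uniform admissibility at the places of $S$ away from $p$. At $p$ and at $Q$, the relevant vectors inject into Jacquet modules of dimension at most $24$ at each place. So there is a constant $c_1$ such that every nilpotent Hecke operator has vanishing $c_1$-th power.

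\subsection{Auxiliary primes}
Fix $n>c_0$ and take $\Theta$ from Proposition \ref{theta}. By Proposition \ref{lift}(1), it is congruent modulo $p^n$ to an ordinary cusp form in every weight $k\geq3$ of some progression $1+m_0\Z_{>0}$. Choose $k$ in this progression so that the rank of $S_k^{\rm ord}(\cU)$ is maximal. Let $\TT^0$ be the $\cO$-algebra generated by our operators on this module. By Chebotarev's theorem, the characteristic polynomial of each element of $G_K$ has coefficients in $\TT^0$.

Lemma \ref{regular} gives elements $g_{n,i}\in G_\infty$, tending to $g_i$ as $n\to\infty$, which have distinct eigenvalues at all tempered points of $\TT^0$. Let $D^0$ be the product of the squares of their discriminants. Then
\[
p^e\tau^{c_1}=D^0D^*
\]
for some integer $e$ and some $D^*\in\TT^0$, both depending on $n$. Write $D^*$ as a polynomial in our operators, and put $N=en^2+n$.

Now choose degree one primes $\fq_1,\dots,\fq_\delta$ of $K$, above distinct rational primes and not involved in $D^*$. Call this set $Q$. We require a Frobenius element $\Fr_i$ at $\fq_i$ to be so close to $g_{n,i}$ that the following hold, where $\fa$ is the augmentation ideal of $R[\Delta]$.
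\begin{itemize}
\item The characteristic polynomials of $\Fr_i$ and $g_{n,i}$ agree in $\TT^0/p^N$, and $\Fr_i\to g_i$ as $n\to\infty$.
\item The norm $q_i$ is $1$ modulo $p^N$, and $R[\Delta]/(p^N,\fa^n)$ is a truncated polynomial ring over $R/p^N$.
\item In this ring, the sum of the values of any coroot on $\mathbb F_{\fq_i}^\times$ is zero.
\end{itemize}
The last two conditions only ask that $q_i$ be $p$-adically close to $1$. We write $x_{ij},u_{ij},\nu_i,P_i$ for the objects attached to $\fq_i$.

Finally, increase $k$ by a sufficiently divisible integer. By Proposition \ref{lift}(2) and maximality of the rank, this does not change the Hecke module $S_k^{\rm ord}(\cU)/p^N$. By Proposition \ref{lift}(3), it makes $S_k^{\rm ord}(\cU_1(Q))$ free over $R[\Delta]$.

Let $M_n$ be the localization of this module at the eigenvalues of $\Theta$ away from $Q$. Let $\TT_n$ be the $\cO$-algebra generated by the operators away from $Q$ on $M_n$. The module $M_n$ contains a form $\Psi\equiv\Theta\pmod{p^n}$ of level $\cU$, which defines $\lambda_n:\TT_n\to\cO/p^{n-c_0}$. Let $D\in\TT_n$ be the symmetric expression
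\[
D=\prod_i\prod_{j\neq j'}(\alpha_{ij}-\alpha_{ij'})(\alpha_{ij}-q_i\alpha_{ij'})
\]
in the roots $\alpha_{ij}$ of the characteristic polynomial of $\Fr_i$. By construction,
\begin{equation}\label{almost}
p^e\tau^{c_1}-DD^*\ \text{ is divisible by $p^N$ on the forms of level $\cU$ in $M_n$.}
\end{equation}

\subsection{Deforming the local condition}
Fix a non-principal ultrafilter on the integers $n$; the words \emph{almost all $n$} refer to it. Put $\cT=\prod_n\TT_n$, and let $\lambda:\cT\to\cO$ be the limit of the $\lambda_n$. Extend $\lambda$ to $\cT[\mu]\to\cO[\mu]$. Let $\cT'=\cT[x_{ij},u_{ij}]$, acting on $\prod_nM_n$. It is integral over $\cT$ by Proposition \ref{galois}(3). Define
\[
\fj=\big(u_{ij}-1-\mu P_i(x_{ij})\big)_{i,j}\subset\cT'[\mu].
\]

\begin{lm}\label{key}
If $h\in\cT[\mu]$ and $D^mh\in\fj$ for some $m$, then $\lambda(h)=0$.
\end{lm}

\begin{proof}
We may assume $m>\deg h$. Fix $n\geq m$, put $M^*=\Hom_R(M_n,R)$, and consider
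\[
\mathcal M=M^*[\mu]/(p^N,\mu^m,\fj).
\]
Filter $M^*[\mu]/p^N$ by the powers of $(\fa,\mu)$. In degrees less than $m$, the graded module is the polynomial module over $\overline M=M^*/(p^N,\fa)$ in the variables $\mu$ and $Y_{ij}=u_{ij}-1$. The initial forms $Y_{ij}-\mu P_i(x_{ij})$ form a regular sequence on this polynomial module. Hence the $\mu$-adic graded pieces of $\mathcal M$ are $m$ copies of $\overline M$. In particular $\mathcal M$ is free over $R/p^N$.

The ideal $J=(p^N,\fa^n)$ kills $\mathcal M$. In the Hecke algebra at $\fq_i$, the quadratic relation for a simple reflection $s$ has the form $T_s^2=q_iT_{s^2}+c_sT_s$. Here $c_s$ is a multiple of the sum of the values of a coroot \cite{Vi}. Modulo $J$, this Hecke algebra is therefore a quotient of the group algebra of the monomial matrices. The operators $T_\varrho$ attached to permutation matrices $\varrho$ then permute the pairs $(x_{ij},u_{ij})$, so they act on $\mathcal M$.

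Let $\mathbf e$ be the product over $i$ of the sums $\sum_\varrho T_\varrho$. It commutes with $\TT_n$, and it maps forms of level $\cU_0(Q)$ to forms of level $\cU$. By \eqref{almost}, the operator $(p^e\tau^{c_1}-DD^*)\mathbf e$ kills $\overline M$. Its $m$-th power therefore kills $\mathcal M$. Thus $(p^e\tau^{c_1}\mathbf e)^m$ acts on $\mathcal M$ as a multiple of $D$. Since $D^mh$ kills $\mathcal M$, so does $(p^e\tau^{c_1}\mathbf e)^{m^2}h$. Freeness and the choice of $N$ give
\[
(\tau^{c_1}\mathbf e)^{m^2}h\,\mathcal M\subset p^n\mathcal M .
\]

The form $\Psi$ is fixed by $\Delta$, and is fixed modulo $p^n$ by each $T_\varrho$. By Proposition \ref{theta}(3) it is killed modulo $p^n$ by $P_i(x_{i1})$, hence by every $P_i(x_{ij})$. So evaluation at $\Psi$ defines a map
\[
\mathcal M\to R[\mu]/(p^n,\mu^m),
\]
whose image contains $p^{c_0}$. It follows that
\[
p^{c_0}\big(24^\delta\lambda_n(\tau)^{c_1}\big)^{m^2}\lambda_n(h)\equiv0\pmod{p^n}.
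\]
In the limit we get $\lambda(h)=0$, because $\lambda(\tau)\neq0$.
\end{proof}

\subsection{The lattice}
Let $\cA_n$ be the image of $\TT_n[G_K]$ in $\prod_yM_4(\overline\Q_p)$, where $y$ runs over the systems of eigenvalues in $M_n$.

\begin{lm}\label{finite}
The $\TT_n$-module $\cA_n$ has a bounded number of generators.
\end{lm}

\begin{proof}
All $\rho_y$ have the same residual semisimplification, and they ramify at a bounded number of places. So a fixed open subgroup of $G_K$ has pro-$p$ image with a bounded number of topological generators. Hence the algebra $\cA_n$ is generated by a bounded number of group elements. It satisfies the standard identity of degree $8$, and each word in the generators is integral of degree $4$ over $\TT_n$. Shirshov's height theorem gives the result.
\end{proof}

Thus $\cA=\prod_n\cA_n$ is a finite $\cT$-module. It is spanned by the image of the group $\mathcal G=\prod_nG_K$. We let $\mathcal G$ act on $V$ and $\epsilon$ through the limit map $\mathcal G\to G_K$.

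By Lemma \ref{key}, there is a prime $\mathfrak P\supset\fj$ of $\cT'[\mu]$ with $D\notin\mathfrak P$ and $\mathfrak P\cap\cT[\mu]\subset\ker\lambda$. By going-up, it is contained in a prime $\mathfrak Q$ lying over $\ker\lambda$.

The map $\cT'\to\prod_{n,y}\overline\Q_p$ has nil kernel. So a minimal prime below $\mathfrak P$ is the kernel of a map $\cT'[\mu]\to\cK[\mu]$, where $\cK$ is an ultraproduct of copies of $\overline\Q_p$ indexed by the pairs $(n,y)$. The $\rho_y$ define a representation $\rho:\cA\to M_4(\cK)$. Since $\tau D\neq0$ in $\cK$, almost all of these $y$ are tempered and satisfy $D(y)\neq0$.

Choose a valuation ring $\cV$ of $\cK(\mu)$ containing the image of $\cT'[\mu]$, with a prime over $\mathfrak P$ and with maximal ideal over $\mathfrak Q$. Its residue field $\Bbbk$ contains $\Phi(\mu)$. By Lemma \ref{finite}, $\rho$ has stable $\cV$-lattices. By the Brauer--Nesbitt theorem their reductions have the constituents $V$, $\epsilon$ and $1$, each once.

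Choose $a\in\cO[G_K]$ which kills $V$ and $\epsilon$ and is non-zero on the trivial representation. Exactly one eigenvalue of $\rho(a)$ is a unit of $\cV$, and the corresponding projector lies in $\cV[\rho(a)]$. Let $\mathbf v\in\cK^4$ be an eigenvector for it. Put
\[
\Lambda=\cV\cA\,\mathbf v,\qquad\overline\Lambda=\Lambda\otimes_\cV\Bbbk .
\]
The module $\Lambda$ is free of finite rank, and the only simple quotient of $\overline\Lambda$ is the trivial representation.

Suppose $\Lambda$ has rank one. Then almost all $\rho_y$ contain a character whose restriction at each $w\mid p$ is $\psi_{w,1}$ or $\psi_{w,2}$, since $\psi_{w,3}$ and $\psi_{w,4}$ have non-trivial reduction. Its inertial exponents at $w$ and $\bar w$ have sum at least $2k-2$. Purity of weight $-1$ requires the sum to be $1$, a contradiction.

Hence $\overline\Lambda$ has a quotient $X$ which is a non-split extension of $\mathcal G$-modules
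\begin{equation}\label{ext}
0\to W\otimes\Bbbk\to X\to\Bbbk\to0,\qquad W=V\ \text{ or }\ W=\Phi(1).
\end{equation}

\begin{lm}\label{local}
For $w\in S$ put $\mathcal G_w=\prod_nG_{K_w}$.
\begin{enumerate}
\item If $W=V$ and $w\mid p$, the push-out of \eqref{ext} to $V_w^-$ splits over $\mathcal G_w$.
\item If $W=\Phi(1)$, then \eqref{ext} splits over $\mathcal G_w$ for all $w\in S$.
\item The relation $\nu_i-1=\mu P_i(\Fr_i)$ holds on $X$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $w\mid p$. The second step of the flag in Proposition \ref{galois}(2) induces a $\mathcal G_w$-submodule $X'\subset X$. Its constituents are among $V_w^+$ and $1$, and those of $X/X'$ are among $\epsilon$ and $V_w^-$. By admissibility these two sets of characters are disjoint. So $X'$ surjects onto $\Bbbk$, and it gives the required splitting in both cases.

Let $v\in S$ not lie above $p$. Proposition \ref{galois}(5) gives a $\mathcal G_w$-stable line in $\cK^4$ whose character has trivial reduction. Neither $V$ nor $\epsilon$ has local invariants. So this line lies in the span of $\Lambda$, and its reduction maps onto the quotient $\Bbbk$. This splits \eqref{ext} at $w$.

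If $\bar w\neq w$, duality gives a $\mathcal G_{\bar w}$-equivariant quotient of $\cK^4$ whose character reduces to $\epsilon$. Suppose $W=\Phi(1)$. Neither $V$ nor $1$ has a local quotient $\epsilon$. We therefore obtain a surjection $\overline\Lambda\to\Bbbk(1)$ which factors through $X$ and is non-zero on $W$. This splits \eqref{ext} at $\bar w$.

For (3), the condition $D(y)\neq0$ makes $\rho_y$ a direct sum of four characters at $\fq_i$. Hence
\[
\rho\big(\nu_i-1-\mu P_i(\Fr_i)\big)=\sum_j\big(u_{ij}-1-\mu P_i(x_{ij})\big)e_{ij},
\]
where the spectral projectors satisfy $De_{ij}\in\cT'[\rho(\Fr_i)]$. Since $\fj\subset\mathfrak P$ and $D\notin\mathfrak P$, the set $D^{-1}\fj$ maps into the maximal ideal of $\cV$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Let $b:\mathcal G\to W\otimes\Bbbk$ be a cocycle defining \eqref{ext}. It is the restriction of a $\lambda$-linear map on $\cA$. Expand it in a $\Phi$-basis of $\Bbbk$. Each of the finitely many components $b'$ satisfies the splitting conditions of Lemma \ref{local}, and some component is not a coboundary. After scaling, $b'$ takes values in a lattice $W^\circ\subset W$, and the splittings in Lemma \ref{local}(2) are integral.

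Fix $m$. Take generators of $\cA$ whose components generate each $\cA_n$. For almost all $n$, their values under $b'$ define a $\lambda_n$-linear map $\cA_n\to W^\circ/p^m$. Otherwise the violated relations would assemble to a violated relation in $\cA$. For the same reason, this map restricts to a continuous cocycle $b_n$ on $G_{K,S\cup Q}$ for almost all $n$. Its limit is $b'\bmod p^m$.

We claim that $b'$ vanishes on the inertia elements at the $\fq_i$ and $\bar\fq_i$. If $W=V$, the tame relation shows that these values are fixed by $g_i$ or by $g_i^c$. They vanish by Lemma \ref{elements}(3) and duality.

If $W=\Phi(1)$, let $a_i,a_i'\in\cO$ be the limits of the valuations of the Kummer classes $b_n$ at $\fq_i,\bar\fq_i$. Pair $b_n$ with a homomorphism $\theta:\Gal(\widetilde K/K)\to\Z_p$. The local terms in $S$ vanish by Lemma \ref{local}(2). Global reciprocity gives
\[
\sum_i\big(a_i\theta(g_i)+a_i'\theta(g_i^c)\big)=0
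\]
for all $\theta$. So $a_i=a_i'=0$ by Lemma \ref{elements}(1), and the claim follows.

For almost all $n$, the cocycle $b_n$ therefore lies in the finite set $Z^1(G_{K,S},W^\circ/p^m)$, and so is independent of $n$. Letting $m$ vary, we see that $b'$ is inflated from a continuous cocycle on $G_{K,S}$.

Suppose $W=\Phi(1)$. Then every component of $b$ defines a class in $\Leo$. Lemma \ref{local}(3) gives
\[
0=b(\nu_i)=\mu\det(1-g_i\mid V)\,b(g_i).
\]
Both $\mu$ and the determinant are non-zero in $\Bbbk$, so $b(g_i)=0$ for all $i$. By Lemma \ref{elements}(2), the extension \eqref{ext} splits, a contradiction.

Thus $W=V$. By Lemma \ref{local}(1), some component of $b$ is a non-zero class in $\Sel(K,V)$. \qed

\section{Level raising and Heegner points}

In this section we prove Theorem \ref{thm1}. Write $V=V_\pi$.

\subsection{The Shimura curve}
We choose $K$ with the following properties.
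\begin{itemize}
\item It splits above $p$, and it ramifies at some place $v_1$ where $\pi$ is unramified.
\item It is non-split at each $v\nmid p$ where $\pi$ ramifies, except possibly at one place $v_0$ where $\pi$ is a discrete series.
\item $w(\pi_K)=-1$ and $L(\pi\otimes\eta,1/2)\neq0$.
\end{itemize}
At a discrete series place both local signs occur as $K_v$ varies \cite{Wa2}. So (JL) allows us to arrange $w(\pi_K)=-1$. Then $w(\pi\otimes\eta)=+1$, and \cite{FH} gives the non-vanishing.

We have $H^1_f(F,V\otimes\eta)=0$ by \cite{YZZ,Ne1}. By Lemma \ref{BK}, $\Sel(K,V)$ is therefore a line, spanned by the restriction of a cocycle $z_0$ on $G_{F,S}$. We assume from now on that $L'(\pi_K,1/2)=0$, and derive a contradiction.

Let $\mathbb B$ be the incoherent quaternion algebra determined by the local signs of $\pi_K$, and let $\pi'$ be the transfer of $\pi$ to $\mathbb B^\times$. Choose a tame level $U^p\supset C^p_{\max}$ as follows. At non-split $v\in S$, take $U_v\supset C(F_v)$ fixing a line in $\pi_v'$, as the theorem of Tunnell and Saito permits. At $v_0$ take the level of the new vector. Elsewhere take a maximal order.

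Let $X_r$ be the Shimura curve, modulo the centre, with tame level $U^p$ and with upper unipotent level modulo $p^r$. For large $r$ it has a smooth model $\cX_r$ over the $S$-integers of $F$. By \cite{YZZ}, the ordinary line in $(\pi')^{U^p}$ is spanned by a non-constant map $\phi:X_r\to A$. Here $A$ is a power of the abelian variety attached to $\pi$, large enough to carry the eigenvalues $\kappa(a)$. We identify elements of $\mathbb B_f^\times$ with the CM points by $K$ which they define. The Galois group of $K$ acts on these points through $C(\A_f)$.

Let $\Sigma$ be the torsion subgroup of $\mathfrak G=C(F)\backslash C(\A_f)/C^p_{\max}$. It is finite, and $\mathfrak G/\Sigma\simeq\Z_p^d$.

\begin{lm}\label{AO}
For infinitely many $j$, the point $\sum_{\sigma\in\Sigma}\phi(\sigma x_{p^j})$ has infinite order.
\end{lm}

\begin{proof}
The primes of $K$ which are inert over $F$ split completely in the extension with group $\mathfrak G$. So $A$ has finite torsion over this extension. If the lemma fails, the sum is therefore constant along a subsequence.

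The points $(\sigma x_{p^j})_\sigma\in X_r^\Sigma$ are special and lie in one Hecke orbit. After passing to a subsequence, their Zariski closure is a special subvariety with no constant coordinate \cite{KY}. It is not a full component, because $\phi$ is non-constant on each component of $X_r$. So two coordinates $\sigma\neq\sigma'$ satisfy a fixed Hecke relation.

Represent $\sigma/\sigma'$ by $t\in C(\A_f)$. There are then $k_j\in C(F)$ such that $x_{p^j}^{-1}k_jtx_{p^j}$ stays in a compact set. Considering eigenvalues, we see that $k_jt$ is bounded in $C(\A_f)$. As $C(F)$ is discrete, we may assume that $k_j$ is constant, and then that $k_j=1$. Since $\varsigma$ is generic, boundedness forces $t_p=1$.

Some power of $t$ lies in $C(F)C^p_{\max}$. Its rational factor is trivial at $p$, hence trivial. As $C(\A_f^p)/C^p_{\max}$ is torsion-free, we get $t\in C^p_{\max}$. This contradicts $\sigma\neq\sigma'$.
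\end{proof}

Take $j$ large as in the lemma. Some finite order character of $\mathfrak G/\Sigma$ gives a non-zero component of $\phi(x_{p^j})$. Fix a quotient $\Gamma\simeq\Z_p$ through which this character factors. Let $\bchi$ be the tautological character with values in $\cO[[\Gamma]]=\cO[[t]]$.

\subsection{Heegner classes in the Hida family}
Let $\II=\cO[[s]]$ parametrize a sufficiently small disc of parallel weights, with $s=0$ corresponding to weight two.

\begin{lm}\label{family}
There are a character $\kappa_s:F_p^\times\to\II^\times$ deforming $\kappa$, a rank two representation $\bT$ of $G_{F,S}$ over $\II$ deforming a lattice $T\subset V$, and a class
\[
\Omega\in\varprojlim_j\varinjlim_rH^1(\cX_r,\bT/\mathfrak m_\II^j)
\]
with the following properties. The representation $\bT$ has determinant $\epsilon$, and above $p$ it has the quotient $\kappa_s^{-1}$. The operator $U_a$ acts on $\Omega$ by $\kappa_s(a)$, and $T_v$ acts by the trace of arithmetic Frobenius. At $s=0$, the class $\Omega$ is a non-zero multiple of the pull-back by $\phi$ of the Kummer torsor of $A$.
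\end{lm}

\begin{proof}
By Hida theory \cite{Hi,Di}, the ordinary part of the geometric $H^1$ is locally free over the weight space at a cuspidal point, and commutes with specialization there. The generalized eigenspace of $\phi$ in weight two is $V^\vee$. On a small disc it extends to a summand of rank two. The Galois action on this summand is irreducible, so the Hecke operators act by scalars. Let $\bT$ be the dual of a lattice in it. The identity map gives a Galois invariant eigenclass in the geometric $H^1$ with coefficients in $\bT$.

The tower $X_r$ has finitely many geometric components. Choose a prime $v\notin S$ acting trivially on them. Then $T_v-N(v)-1$ kills the geometric $H^0$, and is non-zero on $\phi$. By the Leray spectral sequence, its square applied to an invariant geometric class has a canonical lift to $H^1(\cX_r,-)$. This defines $\Omega$. The last assertion holds for the geometric classes by multiplicity one, hence for their canonical lifts.
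\end{proof}

Let $K(x_a)$ be the field of definition of $x_a$. The distribution relation in the proof of Lemma \ref{limit} shows that the limit
\[
z=\lim_{a\to0}\kappa_s(a)^{-1}\operatorname{Cor}_{K(x_a)/K}\big(\Omega(x_a)\otimes1\big)\in H^1(G_{K,S},\bT[[t]])
\]
exists. We normalize the action of $G_K$ on $\cO[[t]]$ so that the conjugates of $x_a$ are weighted by $\bchi^{-1}$.

\begin{lm}\label{order}
After inverting $p$, we have $z|_{s=0}=t^\ell z_1$ with $\ell\geq1$, where $z_1|_{t=0}$ is a non-zero multiple of $z_0$.
\end{lm}

\begin{proof}
At a finite order character of $\Gamma$, the class $z|_{s=0}$ specializes to a non-zero multiple of the Kummer class of a weighted sum of Heegner points. By the choice of $\Gamma$, one such specialization is non-zero. The specialization at $t=0$ vanishes by the Gross--Zagier formula \cite[Theorem 1.2]{YZZ}. The module $H^1(G_{K,S},T[[t]])[1/p]$ is torsion-free because $V$ is irreducible over $K$. So $z|_{s=0}=t^\ell z_1$ with $\ell\geq1$ and $z_1|_{t=0}\neq0$.

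Let $w\mid p$. Kummer classes lie in $H^1_f$, so the image of $z_1$ in $H^1(K_w,T_w^-[[t]])[1/p]$ vanishes at infinitely many characters. Hence it is torsion. This module has no $t$-torsion, because $V_w^-\neq1$. Thus the image vanishes at $t=0$, and $z_1|_{t=0}\in\Sel(K,V)$.
\end{proof}

\subsection{Level raising}

\begin{lm}\label{g}
There is $g\in G_F\smallsetminus G_K$ such that $u=\epsilon(g)$ has infinite order, $\det(1-g\mid\bT)$ has a simple zero at $s=0$, and $z_0(g^2)$ does not lie in the $u$-eigenline $V_u$ of $g$.
\end{lm}

\begin{proof}
The inertia group at $v_1$ contains an element $g_0\notin G_K$, and $g_0$ acts trivially on $V$. Choose an inertia element $\gamma$ above $p$ with $\kappa(\gamma)=1$ and $\epsilon(\gamma)$ of infinite order. Its eigenvalue $\kappa_s^{-1}(\gamma)$ has non-zero derivative at $s=0$. So $g=g_0\gamma^m$ has the first two properties for all but at most one $m\geq1$.

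We have $z_0(g^2)\equiv2z_0(g)$ modulo $V_u$. Let $G'\subset G_K$ be the kernel of the action on $\bT/s^2$. By \cite{Bo}, some element of $G_K$ acts on $V$ by a scalar different from $1$. It acts trivially on $\ad V$, and the Hochschild--Serre sequence gives $H^1(G_F/G',V)=0$. Hence $z_0(G')$ spans $V$. Multiplying $g$ by an element of $G'$ gives the third property and preserves the first two.
\end{proof}

By Hensel's lemma, for $\sigma$ near $g$ the series $\det(1-\sigma\mid\bT)$ has a simple zero $s_\sigma\in\cO$ near $0$. Fix a linear form $l$ on $\bT$ which is non-zero on $V^{g=1}$, and put
\[
\cL_\sigma(t)=l\big((\sigma-\epsilon(\sigma))\,z(\sigma^2)\big)\big|_{s=s_\sigma}\in\cO[[t]].
\]
Here $\sigma$ acts on the factor $\bT$. The expression depends only on the class of $z$, because $\sigma^2$ is trivial in $\Gamma$. It is continuous in $\sigma$. By Lemmas \ref{order} and \ref{g},
\begin{equation}\label{Lg}
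\cL_g\ \text{ has a zero of exact order $\ell\geq1$ at $t=0$.}
\end{equation}

\begin{prop}\label{raise}
There are inert primes $\fl_n\notin S$ with arithmetic Frobenius elements $\sigma_n\to g$, and ordinary eigenforms $f_n$ on the definite quaternion algebras obtained from $\mathbb B$ by changing the invariant at $\fl_n$, such that:
\begin{enumerate}
\item $V_{f_n}$ and its characters above $p$ converge to those of $V$, and $P_{\bchi}(f_n)\to\cL_g$;
\item $V_{f_n}$ has non-trivial unipotent ramification at $\fl_n$, and $\sigma_n$ has the eigenvalues $1$ and $N(\fl_n)$;
\item $f_n$ satisfies the local hypotheses of Lemma \ref{test}.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\fl$ have arithmetic Frobenius $\sigma$ close to $g$, and let $B$ be the corresponding definite algebra.

\emph{The reciprocity law.} The supersingular points of $\cX_r$ at $\fl$ are rational over the residue field of $K_\fl$, and they form the Shimura set of $B$. This identification is Hecke equivariant. It can be normalized to send each CM point $tx_a$ to the point with the same name \cite{Car,CV}. Define
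\[
f_\fl(x)=l\big((\sigma-N(\fl))\,\Omega(x)(\sigma^2)\big)\big|_{s=s_\sigma}
\]
for supersingular $x$. The prime $\fl$ splits completely in $K(x_a)/K$. Evaluating the corestriction defining $z$ at $\sigma^2$ therefore gives
\[
P_{\bchi}(f_\fl)=\cL_\sigma .
\]
In particular $f_\fl\neq0$. It is an ordinary eigenform with Galois representation $V_\sigma=\bT|_{s=s_\sigma}[1/p]$. This representation is unramified at $\fl$, so we must move $f_\fl$ in its own Hida family.

\emph{Smoothness of that family.} Let $\TT_B$ be the nearly ordinary Hecke algebra of $B$ over $\II[1/p]$, generated by the $T_v$ and $U_a$. It acts faithfully on a finite free $\II[1/p]$-module $\mathbf M$ dual to the space of forms, and its classical points are dense \cite{Hi}. Let $\mathfrak m$ be the maximal ideal of $f_\fl$. A tangent vector at $\mathfrak m$ gives a nearly ordinary first order deformation of $V_\sigma$, and is determined by it. This deformation has determinant $\epsilon$ and weight along our disc. Moreover $\sigma$ keeps the eigenvalue $1$, since the classical points are Steinberg at $\fl$.

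Consider the nearly ordinary first order deformations which are unramified outside $S$ and have constant determinant and constant inertial characters above $p$. For $V$ they are de Rham, hence trivial by purity and \cite[Theorem B]{NT}. They are defined by $\II$-linear equations in finitely many unknowns, so by semicontinuity they are also trivial for $V_\sigma$.

A tangent vector at $\mathfrak m$ which is unramified at $\fl$ is thus a multiple of the tangent to $\bT$. As $s_\sigma$ is a simple zero of $\det(1-\sigma\mid\bT)$, that multiple is zero. So the tangent space injects into the line $H^1(I_\fl,\ad^0V_\sigma)^{\sigma=1}$. It follows that $(\TT_B)_{\mathfrak m}$ is a discrete valuation ring, and that all but finitely many points of the component through $\mathfrak m$ are ramified at $\fl$.

\emph{Deforming the form.} The module $\mathbf M_{\mathfrak m}$ is free over $(\TT_B)_{\mathfrak m}$. Hence $f_\fl$ extends to an eigenform $\mathbf f$ over this component, after removing finitely many other points. Its specializations at $\Phi$-points near $\mathfrak m$ tend uniformly to $f_\fl$. Choosing such a point, and letting $\sigma\to g$, gives (1) and (2).

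Each non-zero classical specialization of $\mathbf f$ lies in a single automorphic representation. It satisfies (a) and (b) of Lemma \ref{test}, since the relevant local invariants have dimension at most one. At $v_0$ we have $H^1(F_{v_0},\ad^0V)=0$. So the local Galois representation is constant on our disc and generically constant on the component. All but finitely many classical specializations are therefore new vectors of $\pi_{v_0}$. These properties are expressed by linear relations among translates. They pass to $\mathbf f$ and to its non-zero specializations, which proves (3).
\end{proof}

\subsection{End of the proof of Theorem \ref{thm1}}
By \eqref{Lg} and the theory of Newton polygons, $P_{\bchi}(f_n)$ has a zero $\chi_n$ of degree at most $\ell$ over $\Phi$, with $\chi_n\to1$. Enlarge $\Phi$ to contain all these zeros, and put $V_n=V_{f_n}\otimes\chi_n$.

For large $n$ the representation $V_n$ is admissible with respect to $S\cup\{\fl_n\}$. At $\fl_n$ this follows from Proposition \ref{raise}(2), and the other conditions hold near $V$. By Lemma \ref{test} and Theorem \ref{main}, we have $\Sel(K,V_n)\neq0$.

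Choose lattices $T_n\subset V_n$ converging to $T$. Choose cocycles $b_n$ with values in $T_n$ which represent Selmer classes and are indivisible in $H^1(K,T_n)$ modulo torsion. For $w\mid p$, their images in $H^1(K_w,T_{n,w}^-)$ are killed by a bounded power of $p$, because $V_w^-\neq1$.

For fixed $m$ and large $n$, we can regard $b_n\bmod p^m$ as a cocycle with values in $T/p^m$. Pair it with an integral multiple of $z_0$. The local terms in $S$ are killed by a power of $p$ independent of $m$ and $n$. By global reciprocity, so is the term at $\fl_n$. That term is the pairing of $b_n(\nu_n)$ with $z_0(\sigma_n^2)$, where $\nu_n$ generates the pro-$p$ tame inertia.

Any limit of the $b_n(\nu_n)$ lies in $V_u$ by the tame relation. It pairs trivially with $z_0(g^2)\notin V_u$, so it is zero. Thus $b_n\bmod p^m$ is unramified at $\fl_n$ for large $n$. Since $Z^1(G_{K,S},T/p^m)$ is finite, a subsequence of the $b_n$ converges to a cocycle $b$ on $G_{K,S}$. Its class lies in $\Sel(K,V)$, and it is non-zero because the $b_n$ are indivisible. So $b$ is cohomologous to a non-zero multiple of $z_0$.

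On the other hand $H^1(K_{\fl_n},V_n)=0$, so $b_n(\sigma_n^2)\in(\sigma_n^2-1)V_n$. Hence $\sigma_n^2-N(\fl_n)^2$ kills $b_n(\sigma_n^2)$. In the limit we get $b(g^2)\in V_u$. Coboundaries also take values in $V_u$ at $g^2$, so this contradicts Lemma \ref{g}.

Therefore $L'(\pi_K,1/2)\neq0$, and so $L'(\pi,1/2)\neq0$. \qed

\section{Some arithmetic consequences}

\subsection{Proof of Theorem \ref{thm0}}
Suppose that $L(\pi_K\otimes\chi,1/2)=0$. Since the root number is $+1$, the local signs determine a totally definite quaternion algebra $B\supset K$ to which $\pi$ transfers. Choose a vector in the transfer which is ordinary at $p$, spherical outside $S$, and $\chi$-equivariant at the non-split places of $S$. Regard it as a function $\mathcal F$ on $\widehat B^\times$ with values in the algebraic weight representation, satisfying $\mathcal F(\gamma x)=\gamma\mathcal F(x)$ for $\gamma\in B^\times$.

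Let $l_0$ be the lowest weight coordinate. Then $f(x)=l_0(x_p^{-1}\mathcal F(x))$ is an ordinary eigenform with $V_f=V_\pi$.

Let $l_C$ be the $C$-invariant linear form on the weight representation. By Waldspurger's formula \cite{Wa1}, all the toric sums $\sum_t\chi(t)^{-1}l_C(\mathcal F(tx))$ vanish. As $a\to0$, the form $l_C\circ x_a$, divided by the lowest weight character of $\diag(a,1)$, tends to a multiple of $l_0$. This multiple is non-zero because $\varsigma$ is generic. (This is the congruence between weights used in \cite{CH}.) The function $x_p^{-1}\mathcal F(x)$ is bounded, so $P_\chi$ vanishes on all prime-to-$p$ translates of $f$. Theorem \ref{main} and Lemma \ref{BK} give $H^1_f(K,V_\pi\otimes\chi)\neq0$. \qed

\subsection{Proof of Theorem \ref{thmE}}
The hypothesis above $p$ says that (ORD) holds and that no $V_v^-$ is trivial. The $p$-parity conjecture is known for elliptic curves over totally real fields; the last cases are in \cite{GM}. So $w(E)=(-1)^r$.

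If $r=1$, Theorem \ref{thm1} shows that $L(E/F,s)$ has a simple zero. The assertions on $E(F)$ and $\Sha(E/F)$ then follow from \cite{ZhS,YZZ,Ne1}.

Let $r=0$. We use Nekov\'a\v r's theorem \cite{Ne2}: a non-CM modular elliptic curve with non-zero central value has finite Mordell--Weil and Tate--Shafarevich groups.

By \cite{FH}, there is a totally real quadratic extension $F'/F$, split above $p$ and at the bad places, for which the twist of $E$ has non-zero central value. Then $\Sel_{p^\infty}(E/F')$ is finite and $w(E/F')=+1$. As $[F':\Q]$ is even, every CM quadratic extension $K/F'$ split at the bad places has $w(E/K)=+1$. By \cite{FH} again, we can choose such a $K$, split above $p$, for which the twist of $E/F'$ has non-zero central value. Then $\Sel_{p^\infty}(E/K)$ is finite.

Theorem \ref{thm0} over $F'$ gives $L(E/K,1)\neq0$, and hence $L(E/F,1)\neq0$. Nekov\'a\v r's theorem gives the remaining assertions. \qed

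\subsection{Proof of Corollary \ref{corE}}
The direct implications are the theorems just quoted. For the converse, let $p\geq5$ split completely in $F(E[3])$, with $E$ of good reduction above $p$. For $v\mid p$ we have $a_v\equiv2\pmod3$ and $|a_v|\leq2\sqrt p<p$. So $E$ is ordinary at every place above $p$. If $\Sha(E/F)$ is finite, the corank of $\Sel_{p^\infty}(E/F)$ equals the rank of $E(F)$, and Theorem \ref{thmE} applies. \qed

\end{document}
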